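# Cubulating ascending HNN extensions of free groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\theta$ be an injective endomorphism of a finitely generated free group $F$, and suppose that the ascending HNN extension $G=F*_\theta$ is hyperbolic. We prove that $G$ is cubulable. Consequently $G$ is linear over $\mathbb Z$ and virtually fibers. This answers questions of Hagen–Wise, Sapir and Kielak. The walls are modelled on the stairsteps that Mj introduced for surface-by-free groups. The proof also uses Mutanguha's relative immersions, Jaikin-Zapirain's theorem on compressed subgroups and the Lovász local lemma. An appendix proves a converse to the malnormal special quotient theorem.

## 1. Introduction

This paper connects mapping tori of free group endomorphisms with hyperbolic groups acting on cube complexes. Let $F$ be a finitely generated free group, let $\theta:F\to F$ be injective, and put
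$$G=F*_\theta=\langle F,t\mid tut^{-1}=\theta(u),\ u\in F\rangle .$$
Mutanguha [Mu] showed that $G$ is hyperbolic exactly when it contains no Baumslag–Solitar subgroup.

A group is *cubulable* if it acts properly and cocompactly on a CAT(0) cube complex. For hyperbolic groups this is equivalent to being virtually compact special [Ag13, Wi], which we shorten to *virtually special*. Among hyperbolic groups, this property passes to quasiconvex subgroups, finite index overgroups and free products.

**Question 1.1.** Suppose that $G=F*_\theta$ is hyperbolic.

1. (Hagen–Wise [HW15, Problem C]) Is $G$ cubulable?
2. (Sapir [Sap, Problem 5.1]) Is $G$ linear?
3. (Kielak; see the Overview of [Mu]) Does $G$ have a finite index subgroup of the form $F_n\rtimes\mathbb Z$?

We answer all three questions affirmatively.

### 1.1. Motivation and context

The groups $F*_\theta$ are always residually finite [BS], but need not be linear [DS]. Sapir conjectured that there are also hyperbolic non-linear examples [Sap]. Button observed that generic examples are linear, by small cancellation [Bu].

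Hagen and Wise cubulated hyperbolic $G$ when $\theta$ has an irreducible train track representative [HW16], and when $\theta$ is an automorphism [HW15]. The second result was reproved and extended in [DKM], and extended to free kernels of infinite rank in [Li]. The recent preprint [OA] treats hyperbolic one-relator groups, and so covers those $G$ that have a one-relator presentation. Our concern is the general endomorphism, which is neither surjective nor irreducible.

The difficulty is that $F$ is not quasiconvex in $G$, so Wise's hierarchy theorem does not apply to the defining splitting. Mj [Mj] met the same difficulty for surface-by-free groups. He built a track transverse to the fibers, called a *stairstep*, out of horizontal *treads* and vertical *risers*. The treads are quasiconvex because they contain no leaves of the ending laminations. A local-to-global argument then shows that the whole track is quasiconvex. A reduction theorem of Manning, Mj and Sageev turns the track into a cubulation.

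We follow this plan, with two changes.

- The stairsteps of [Mj] have long risers. In our setting a vertical line branches at every downward step. We keep one branch as a riser and end all the others on treads. The length needed for the local-to-global argument is placed in the treads.
- In [Mj], finitely generated infinite index subgroups of the fiber are quasiconvex. Here this fails already for $\theta(F)$. We obtain quasiconvex treads by a random construction.

Several other ideas are borrowed. Walls made from pieces of fibers and flow lines go back to Cooper–Long–Reid [CLR] and Hagen–Wise. Our retractions are in the style of [Mi], and the combination argument is in the style of [Gi]. Sub-mapping tori are used as peripheral subgroups in [DKM].

### 1.2. Statement of results

**Theorem 1.2.** *Every hyperbolic ascending HNN extension of a finitely generated free group is cubulable and virtually special.*

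**Corollary 1.3.** *Such a group embeds in some $\mathrm{GL}_n(\mathbb Z)$, and has a finite index subgroup of the form $F_m\rtimes\mathbb Z$ with $m$ finite.*

**Corollary 1.4.** *Every hyperbolic ascending HNN extension of a free group of arbitrary rank is cubulable.*

The stairsteps prove the following case of Theorem 1.2. No irreducibility is assumed, and the proof does not use [HW15] or [HW16].

**Theorem 1.5.** *If $\theta$ is induced by an expanding immersion of a finite graph and $F*_\theta$ is hyperbolic, then $F*_\theta$ is virtually special.*

The general case reduces to this one by Dehn filling, through the next result.

**Theorem 1.6.** *Let $G$ be a torsion-free hyperbolic group and $\mathcal P$ a finite malnormal collection of infinite, quasiconvex, virtually special subgroups. There is a finite set $B\subset G\setminus\{1\}$ with the following property. Suppose that finite index subgroups $N_P\lhd P$, for $P\in\mathcal P$, avoid $B$, and that $G/\langle\!\langle N_P:P\in\mathcal P\rangle\!\rangle$ is virtually special. Then $G$ is virtually special.*

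Theorem 1.2 relies on the theorem of Hagen and Wise [HW15] that hyperbolic groups $F_n\rtimes\mathbb Z$ are cubulable. We use it for surjective $\theta$ and for the peripheral subgroups in Section 7.

### 1.3. Scheme of the paper

Section 2 recalls walls and immersions, and Section 3 studies how the fibers of $G$ overlap. Section 4 defines stairsteps, states the main technical result (Theorem 4.3) and deduces Theorem 1.5. Section 5 constructs the treads, and Section 6 proves Theorem 4.3. Section 7 treats arbitrary endomorphisms. Theorem 1.6 is proved in the appendix, which depends only on Section 2.1.

## 2. Walls, immersions and sheets

### 2.1. Walls and a reduction theorem

**Definition 2.1.** A *quasiconvex wall* in a hyperbolic group $G$ is a partition of $G$ into two sides with the following property. It is preserved by a quasiconvex subgroup $L$, and the edges of a Cayley graph that join the two sides form finitely many $L$-orbits. The wall *cuts* $g\in G$ if, for some $u\in G$, the points $g^nu$ lie on one side for $n\gg0$ and on the other side for $n\ll0$.

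If the wall cuts $g$, then no nonzero power of $g$ preserves it. Hence $g^nu$ leaves every neighborhood of $L$ as $|n|\to\infty$. A $g$-periodic bi-infinite path therefore crosses the wall a finite odd number of times.

Suppose that $G$ acts freely and cocompactly on a simply connected complex. An $L$-invariant $\mathbb Z/2$-valued $1$-cocycle with $L$-finite support is a coboundary, and so defines a quasiconvex wall. This wall cuts $g$ if some $g$-periodic path crosses the support a finite odd number of times.

**Proposition 2.2.** *Let $\mathcal W$ be a finite set of quasiconvex walls in a hyperbolic group $G$. Suppose that every quasiconvex subgroup containing no element cut by a translate of a wall in $\mathcal W$ is virtually special. Then $G$ is virtually special.*

*Proof.* Discard the walls that cut nothing. By [Sag], $G$ acts cocompactly on the dual CAT(0) cube complex. Each hyperplane stabilizer contains a conjugate of one of the groups $L$ with finite index, so it is quasiconvex. By [GM23, Theorem A], all cell stabilizers are quasiconvex.

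If a wall cuts $g$, then at least $n-O(1)$ of its translates by powers of $g$ separate $u$ from $g^nu$. So $g$ stabilizes no cell, and the cell stabilizers are virtually special by hypothesis. By [GM23, Theorem D], a hyperbolic group acting cocompactly on a CAT(0) cube complex with quasiconvex, virtually special cell stabilizers is virtually special. ∎

### 2.2. Expanding immersions

**Definition 2.3.** Let $T$ be a simplicial tree, not a point, on which $F$ acts minimally with trivial edge stabilizers. An *expanding immersion* for $\theta$ is a continuous injective map $f:T\to T$ that takes vertices to vertices and satisfies $f(uy)=\theta(u)f(y)$, and for which the length of $f^n(e)$ tends to infinity for every edge $e$. It is *free* if $F$ acts freely on $T$.

Theorem 1.5 concerns the free case. Replacing $\theta$ by a power replaces $G$ by a subgroup of finite index. We may therefore assume that $f$ stretches every arc by a factor between $2$ and some integer $\lambda$.

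Define $h:G\to\mathbb Z$ by $h(F)=0$ and $h(t)=-1$. Let $\mathcal T$ be the direct limit of $T\xrightarrow{f}T\xrightarrow{f}\cdots$. It is an increasing union of trees $T=T_0\subset T_1\subset\cdots$, so any two points are joined by a unique arc. The action of $F$ on $T$ extends to an action of $G$ on $\mathcal T$, in which $t$ extends $f$ and $T_n=t^{-n}T$.

A *sheet* is a translate $S=gT$, indexed by the coset $gF$. It carries the simplicial structure and the metric transported from $T$. Its *level* is $h(g)$, its stabilizer is $G_S=gFg^{-1}$, and its *parent* is $S^+=gt^{-1}T$. We speak accordingly of children, ancestors, and descendants of a given *depth*. A sheet is its own descendant of depth zero.

The sheets are the vertices of the Bass–Serre tree of $G$, and any two have a common ancestor. We have $S\subset S^+$ and $G_S\le G_{S^+}$. Every arc $\alpha\subset S$ satisfies
$$2|\alpha|_S\le|\alpha|_{S^+}\le\lambda|\alpha|_S.\tag{2.1}$$
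The group $\ker h=\bigcup_nG_{T_n}$ acts on $\mathcal T$ with trivial arc stabilizers.

## 3. The geometry of sheets

In Sections 3–6, $G$ is hyperbolic and $f$ is free. Put $X=T/F$, and write $f$ also for the induced map $X\to X$.

Let $\Xi$ be the graph formed from the *disjoint* union of all sheets by joining each vertex $(S,v)$ to $(S^+,v)$ with a *vertical* edge. The group $G$ acts freely and cocompactly on $\Xi$, so $\Xi$ is hyperbolic. Write $d$ for its metric. Collapsing the vertical edges gives a map $\Xi\to\mathcal T$.

The descendants of $T$ of depth $n$ are the elevations of the immersion $f^n:X\to X$. Only finitely many of them pass through a given point. Fiber products of finite graphs are finite, which gives the following.

> (FP) Fix $m$ and $n$. The intersecting pairs $(S,S')$ of descendants of $T$ of depths $m$ and $n$ form finitely many $F$-orbits. For each such pair, $G_S\cap G_{S'}$ acts cocompactly on $S\cap S'$.

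### 3.1. Overlaps

**Lemma 3.1.** *In proving Theorem 1.5, we may assume that $G_S\cap G_{S'}$ is trivial or cyclic whenever $S$ and $S'$ are distinct children of one sheet.*

*Proof.* Among the finite index subgroups of $G$ that arise from free expanding immersions, choose one for which $F$ has least rank.

Suppose that $\theta(F)\le H\le F$, with $H$ finitely generated. The minimal subtree of $H$ contains $f(T)$. So $f$ restricts to a free expanding immersion for $\theta|_H$, and $H*_{\theta|_H}=F*_\theta$. Hence $\operatorname{rk}H\ge\operatorname{rk}\theta(F)$. In other words, $\theta(F)$ is *compressed* in $F$.

Jaikin-Zapirain [JZ] proved that a compressed subgroup $H$ of a free group $F$ is strongly inert. This means that, for every finitely generated $U\le F$,
$$\sum_{u\in U\backslash F/H}\overline{\operatorname{rk}}\,(U\cap uHu^{-1})\le\overline{\operatorname{rk}}\,U,\qquad\text{where }\overline{\operatorname{rk}}=\max(\operatorname{rk}-1,0).$$
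Take $U=H=\theta(F)$. The trivial double coset already contributes the whole right side, so all the other intersections have rank at most one. ∎

We make this assumption for the proof of Lemma 3.3.

**Lemma 3.2.** *Let $1\ne g\in G_S$ have axis $\ell\subset S$. Every descendant of $S$ that contains $\ell$ is stabilized by a nonzero power of $g$. The depths of these descendants are bounded.*

*Proof.* Let $S'\supset\ell$ be a descendant of depth $n$. The element $g$ permutes the finitely many such sheets, so $g^j\in G_{S'}$ for some $j\ge1$.

Let $a$ be the translation length of $g$ in $S$. By (2.1), $g^j$ has translation length at most $2^{-n}ja$ in $S'$. So the stable translation length of $g$ in $\Xi$ is at most $2^{-n}a$. It is positive because $G$ is hyperbolic, and this bounds $n$. ∎

**Lemma 3.3.** *After replacing $\theta$ by a power, there are an integer $R\ge\lambda$ and a set $E$ of edges of $X$ with the following properties.*

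1. *If $S'$ has lower level than $S$ and is not a descendant of $S$, then $S\cap S'$ has diameter at most $R$ in $S$.*
2. *If $S'$ is any sheet that is not a descendant of $S$, then each edge of $S'$ meets $S$ in a set of $S$-length at most $R$.*
3. *The image under $f$ of every edge crosses an edge of $E$. Each $e\in E$ is crossed at least three times by $f(e)$, and has an interior fixed point $x_e$ at which $f$ preserves orientation.*

*Proof.* (1) By (FP) and Lemmas 3.1 and 3.2, there is $k\ge1$ with the following property. If $S_1,S_2$ are distinct children of one sheet and $S_2'$ is a descendant of $S_2$ of depth $k$, then $G_{S_1}\cap G_{S_2'}=1$. By (FP) again, the diameter of $S_1\cap S_2'$ in $S_1$ is at most some constant $R$.

Now suppose that $S'$ is not a descendant of $S$ and lies at least $k$ levels below it. Let $S_1$ and $S_2$ be the children of their lowest common ancestor that lie above $S$ and $S'$ respectively. Then $S'$ is contained in a descendant of $S_2$ of depth $k$. So $S\cap S'$ has diameter at most $R$ in $S_1$, and hence in $S$. Thus (1) holds for $\theta^k$ and for all its powers.

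(3) Say that an edge $e$ *leads to* $e'$ if some $f^n(e)$ crosses $e'$. Let $E$ be the set of edges $e$ such that every edge to which $e$ leads also leads back to $e$. Every edge leads to $E$, and the images of edges of $E$ cross only edges of $E$.

Since lengths grow, each $e\in E$ is crossed at least three times by some $f^n(e)$. A crossing that is neither the first nor the last contains an interior fixed point of $f^n$. Now pass to a large even common multiple of these exponents.

(2) Increase $R$ so that it is at least the final value of $\lambda$. Let $A$ be the lowest common ancestor of $S$ and $S'$, so $A\ne S$. If $S'$ is $A$ or a child of $A$, then its edges have $A$-length at most $\lambda$. Otherwise apply (1) to $S'$ and the child of $A$ above $S$. In both cases (2.1) finishes the proof. ∎

We fix this power from now on.

### 3.2. A criterion for quasiconvexity

A *leaf segment* of a sheet $S$ is an edge path in $S$ contained in a single edge of a descendant of $S$. The leaf segments of $T$ are the lifts of the subpaths of the paths $f^n(e)$ in $X$. We use the same name for these subpaths, and for their lifts to any graph over $X$.

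**Lemma 3.4.** *Let $V$ be a subtree of a sheet $S$. If the leaf segments contained in $V$ have bounded length, then $V\to\Xi$ is a quasi-isometric embedding.*

*Proof.* By the hypothesis and Lemma 3.3(2), there is $C$ such that every edge of every sheet meets $V$ in a set of $S$-length at most $C$. A path in $\Xi$ between two points of $V$ projects to a path in $\mathcal T$. This projection covers the arc $\alpha\subset V$ between the two points. So the path has at least $|\alpha|_S/C$ edges. ∎

**Lemma 3.5.** *If $S'$ has lower level than $S$ and is not a descendant of $S$, then the limit sets of $S$ and $S'$ in $\partial\Xi$ are disjoint.*

*Proof.* Let $\Xi(S)$ be the connected subgraph of $\Xi$ spanned by the descendants of $S$. Define a retraction onto $\Xi(S)$ by sending every other vertex $(S'',v)$ to $(S,p(v))$. Here $p:\mathcal T\to S$ is the projection to the subtree $S$. By Lemma 3.3(2) this retraction is Lipschitz. So $\Xi(S)$ is quasiconvex, and likewise $\Xi(S')$.

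By Lemma 3.3(1), $S\cap S'$ contains no axis, so $G_S\cap G_{S'}=1$. Since $G$ acts properly on $\Xi$, the points of $S$ within any given distance of $S'$ form a bounded subset of $\Xi$. Every path from $\Xi(S)$ to $\Xi(S')$ passes through both $S$ and $S'$. Thus $\Xi(S)$ and $\Xi(S')$ are quasiconvex sets with bounded coarse intersections, and they have no common limit point. ∎

## 4. The stairstep construction

### 4.1. Sites

Call a descendant of depth three a *3-sheet*. Let $\Gamma$ be $X$, subdivided so that $f^3:\Gamma\to X$ takes edges to edges. Each 3-sheet of $T$ is a universal cover of $\Gamma$. The 3-sheets through a given lift of an edge $e$ correspond bijectively to the edges of $\Gamma$ over $e$.

Let $x\in T$ be a lift of some $x_e$. There is a unique $u\in F$ with $utx=x$. Put $\tau=(ut)^3$. This element fixes $x$, and it preserves each of the two directions of $\mathcal T$ at $x$.

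The 3-sheet $\tau T$ is called *special* at $x$. It corresponds to the edge of $\Gamma$ that contains $x_e$. The other 3-sheets through $x$ are called *ordinary*, as are the corresponding edges of $\Gamma$. There are at least two ordinary sheets at $x$. Let $\mathcal U_x\subset T$ be their union.

A *site* is a $G$-translate of such a pair $(T,x)$, and we transport these notions to all sites. The pairs $(\tau^kT,x)$, for $k\in\mathbb Z$, are sites with the same element $\tau$.

Each edge of $X$ contains at least two edges of $\Gamma$ lying over $E$, and at most one of these is special. Therefore:
$$\text{every reduced path of length }2\lambda^3\text{ in }\Gamma\text{ contains an ordinary edge.}\tag{4.1}$$

The next proposition supplies the treads. It is proved in Section 5.

**Proposition 4.1.** *For every $D$ there are a finite graph $Z$, a combinatorial immersion $Z\to X$, and a set of marked points in $Z$ with image $\{x_e:e\in E\}$, such that the following holds. Let $\widetilde Z\subset T$ be any lift of the universal cover of a component of $Z$.*

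1. *For each marked point $x\in\widetilde Z$ we have $\mathcal U_x\subset\widetilde Z$. The $D$-balls about $x$ in $\mathcal U_x$ and in $\widetilde Z$ coincide, and contain no other marked point.*
2. *A 3-sheet that is ordinary at one marked point of $\widetilde Z$ is ordinary at every marked point it contains.*
3. *The leaf segments in $\widetilde Z$ that contain no marked point have bounded length.*

### 4.2. Stairsteps

Let $M$ be the mapping torus of $f^3:X\to X$. Its fundamental group is $G_3=h^{-1}(3\mathbb Z)$. The universal cover $\widetilde M$ has the following cells:

- the disjoint union of the sheets whose level is divisible by three;
- a vertical edge from each vertex $(S,v)$ to the same point in the third ancestor of $S$;
- a $2$-cell for each edge $\varepsilon$ of each such sheet $S$, bounded by $\varepsilon$, two vertical edges, and the copy of $\varepsilon$ in the third ancestor.

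Cut $Z$ open at all its marked points. Each marked point gives two points of valence one, which we call *necks*.

**Definition 4.2.** Let $V$ be a component of the cut graph that contains a neck. The *stairstep* $W$ is the graph obtained by attaching a loop to $V$ at each neck. It maps to $M$: the subgraph $V$ maps to $X$, and a loop attached over $x_e$ maps to the closed flow line through $x_e$.

Lift this map to $\widetilde W\to\widetilde M$. The components of the preimage of $V$ in the tree $\widetilde W$ are *landings*. The lines over the loops are *risers*. Each landing is identified with a subtree of a sheet, and each neck of $\widetilde W$ is located at a site.

A neck lies on one landing and one riser. Suppose that a neck is located at $(T,x)$ and has landing $\widetilde V$. Then the necks on its riser are located at the sites $(\tau^kT,x)$ and have landings $\tau^k\widetilde V$. In $\mathcal T$, all these landings lie on the same side of $x$.

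A *tread* of the landing $\widetilde V$ is a subtree $S\cap\widetilde V$ of a 3-sheet $S$ that is ordinary at some neck of $\widetilde V$. We regard it as lying in the sheet $S$. Define a $\mathbb Z/2$-valued cochain $\omega_W$ on $\widetilde M$ as follows.

- On an edge of a sheet $S$, it counts the necks located on that edge of $S$.
- On the vertical edge going up from $(S,v)$, it counts the treads in $S$ that contain $v$.

### 4.3. Main technical theorem

**Theorem 4.3.** *If $D$ is sufficiently large, then the following hold.*

1. *For every stairstep $W$, the map $\pi_1W\to G_3$ is injective and its image $L$ is quasiconvex.*
2. *The cochain $\omega_W$ is a well-defined $L$-invariant cocycle with $L$-finite support. It therefore defines a quasiconvex wall in $G_3$.*
3. *For every nontrivial $g\in\ker h$, some $G$-conjugate of a power of $g$ is cut by a $G_3$-translate of one of these walls.*

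*Proof of Theorem 1.5.* Take these finitely many walls, together with their images under the automorphisms of $G_3$ induced by $t$ and $t^2$. Consider a subgroup of $G_3$ that contains no element cut by a translate of one of them. By (3) it meets $\ker h$ trivially, so it is cyclic. Proposition 2.2 shows that $G_3$ is virtually special. ∎

## 5. Quasiconvexity of treads

In this section we prove Proposition 4.1. Put $R_1=\lambda^3R$.

### 5.1. Leaf segments and cosets

**Lemma 5.1.**

1. *The number $p(n)$ of leaf segments of length $n$ in $X$ is bounded by a polynomial in $n$.*
2. *A leaf segment $\sigma$ of $T$ of length greater than $R_1$ lies in a 3-sheet $S(\sigma)$, and meets every other 3-sheet in length at most $R_1$.*

*Proof.* (1) Such a segment is a subpath of $f^j(ee')$, for some reduced path $ee'$ of length two and some $j\le\lceil\log_2n\rceil$. The path $f^j(ee')$ has length at most $2\lambda^j$.

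(2) Since $|\sigma|>\lambda^3$, the segment lies in a descendant of depth at least four. Let $S(\sigma)$ be the 3-sheet above that descendant, and apply Lemma 3.3(1) and (2.1). ∎

**Lemma 5.2.** *If finitely many cosets of finitely generated subgroups of $F$ have empty intersection, then so do their images in some finite quotient of $F$.*

*Proof.* Let $H$ and $H'$ be finitely generated subgroups. Their product $HH'$ is closed in the profinite topology [RZ]. Their closures in the profinite completion satisfy $\overline H\cap\overline{H'}=\overline{H\cap H'}$ [WZ, Proposition 2.4].

It follows that $\overline C\cap\overline{C'}=\overline{C\cap C'}$ for right cosets $C$ and $C'$ of these subgroups. Indeed, the first fact covers the case of empty intersection and the second covers the other case. By Howson's theorem, $C\cap C'$ is empty or is again a coset of a finitely generated subgroup. Induction and compactness finish the proof. ∎

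### 5.2. The local model

We may assume that $D>R_1$ is an integer. Fix $e\in E$ and a site $(T,x)$ over $x_e$. Let $S_1,\dots,S_r$ be its ordinary sheets, with stabilizers $H_1,\dots,H_r$. Put
$$m=r(R_1+2D+1),\qquad \rho=m+D+1 .$$

Choose representatives for the $F$-orbits of vertices of $T$, one of which is an endpoint of the edge containing $x$. For a vertex $u$ of $\Gamma$, the fiber $S_i(u)$ of $S_i\to\Gamma$ is an $H_i$-orbit. So for each vertex $w$ within distance $\rho$ of a representative, the set $\{g\in F:gw\in S_i(u)\}$ is empty or a coset of $H_i$.

Consider the finite family consisting of these cosets and $\{1\}$. Apply Lemma 5.2 to each subfamily with empty intersection. We obtain a finite index subgroup $F'\lhd F$ with the following property:

> For every $g\in F$ there is $g'\in F$ such that $gw\in F'S_i(u)$ implies $g'w\in S_i(u)$, for all $w,i,u$ as above. If $g=1$, we may take $g'=1$.

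Shrink $F'$ so that $X'=T/F'$ has girth greater than $2\rho+1$. Let $\Gamma_i\subset X'$ be the image of $S_i$, let $U=\bigcup_i\Gamma_i$, and let $x'$ be the image of $x$. The displayed property has three consequences.

- (a) $\Gamma_i=S_i/(H_i\cap F')$, which is a finite cover of $\Gamma$. This holds because distinct fibers $S_i(u)$ have disjoint images.
- (b) Each $\rho$-ball about a vertex of $X'$ is isomorphic over $X$ to a ball in $T$, by a map taking each $\Gamma_i$ into $S_i$.
- (c) The $D$-ball about $x'$ in $U$ is a copy of the $D$-ball about $x$ in $\mathcal U_x$.

Let $O$ be the set of vertices that lie in at least two of the $\Gamma_i$. It contains both endpoints of the edge through $x'$. Let $Y\subset U$ be the subgraph spanned by the vertices within $U$-distance $D$ of $O$.

**Lemma 5.3.** *Every leaf segment in $Y$ has length less than $m$.*

*Proof.* Suppose that there is one of length $m$. Use (b) to transfer it to a leaf segment $\sigma$ of $T$. Every vertex of $\sigma$ is within distance $D$ of two of the $S_i$, and hence of some $S_i\ne S(\sigma)$. By Lemma 5.1(2), each such $S_i$ is within distance $D$ of at most $R_1+2D+1$ vertices of $\sigma$. So $\sigma$ has at most $m$ vertices, a contradiction. ∎

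### 5.3. Proof of Proposition 4.1

The graph $U$ may still contain long leaf segments that avoid $x'$. We remove them by rewiring $U$ outside $Y$.

From now on let $U$, $Y$ and $O$ denote the disjoint unions of the above objects over all $e\in E$, and let $m$ be the largest of the constants. Mark the points $x'$. Add to $U$ one more disjoint copy of $\Gamma$, which we call *spare*. It has no marked points and is not part of $Y$.

Let $\Delta$ be the disjoint union of all the graphs $\Gamma_i$ and the spare copy. It covers $\Gamma$ with some finite degree $q$. The map $\Delta\to U$ is onto. It is injective outside the preimage $Y^\circ$ of $Y$.

**Rewiring.** Let $n$ be a large integer, and let $X''\to X$ be a finite cover of girth greater than $n$. A double prime will denote the fiber product with $X''$ over $X$. Then $\Delta''\to\Gamma''$ is a cover of degree $q$. Call the edges of $(Y^\circ)''$ *rigid*.

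The edges of $\Delta''$ above an edge of $\Gamma''$ form a bijection between two fibers. Keep the rigid edges, and replace the others by a uniformly random bijection between the remaining vertices. Do this independently over the edges of $\Gamma''$. The result is a cover $\Delta^*\to\Gamma''$ that contains $(Y^\circ)''$. Put
$$Z=\Delta^*\cup_{(Y^\circ)''}Y'',$$
and mark all preimages in $Y''$ of the marked points of $Y$.

Each vertex of $Z$ has the same link over $X$ as it had in $U''$. So $Z\to X$ is an immersion. Also, every path of length at most $D$ in $Z$ that starts at a vertex over $O$ stays in $Y''$.

**Properties (1) and (2).** Call a 3-sheet *active* if it is an elevation to $\widetilde Z$ of a component of $\Delta^*$. The active sheets cover $\widetilde Z$. By (a), an edge carrying a marked point over $x_e$ has exactly one preimage in $\Delta^*$ above each ordinary edge of $\Gamma$ over $e$, and it has no other preimage.

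So the active sheets through a marked point are precisely the ordinary ones. This gives (2), and it gives $\mathcal U_x\subset\widetilde Z$. The rest of (1) follows from (c), since the $D$-ball about $x'$ was not rewired.

**Property (3) when $S(\sigma)$ is not active.** Let $\sigma\subset\widetilde Z$ be a leaf segment of length greater than $R_1$. It is covered by active sheets, each of which meets it in length at most $R_1$. Where $\sigma$ leaves an active sheet, there is a vertex lying in two active sheets. Such a vertex lies over $O$.

Thus every point of $\sigma$ is within $R_1<D$ of a vertex over $O$. So $\sigma$ maps into $Y$, and $|\sigma|<m$ by Lemma 5.3.

**Property (3) when $S(\sigma)$ is active.** Now $\sigma$ comes from a leaf segment in $\Delta^*$. Call an edge of $\Delta^*$ marked if its image carries a marked point. It suffices to show that, with positive probability, every leaf segment of length $n$ in $\Delta^*$ crosses a marked edge.

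Fix a leaf segment $\gamma$ of length $n$ in $\Gamma''$, and a starting vertex above it. By the girth condition $\gamma$ is embedded, so the random bijections along it are independent. By Lemma 5.3, no lift of a subpath of $\gamma$ consists of $m$ rigid edges.

Put $\kappa=2m+2\lambda^3$. We claim that, whatever the position of the lift after $s\le n-\kappa$ steps, it crosses a marked edge within the next $\kappa$ steps with probability at least $q^{-\kappa}$.

The lift takes its first non-rigid step after time $s$ at a time $a\le s+m$. By (4.1), there is a time $j$ with $s+2m<j\le s+\kappa$ at which $\gamma$ crosses an edge lying over an ordinary edge of $\Gamma$. Above this edge of $\gamma$ lies a marked rigid edge. Follow rigid edges backwards from it along $\gamma$ for as long as possible. We stop at a vertex $z$, at a time $b>s+m\ge a$, whose incoming edge above $\gamma$ is not rigid.

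Every fiber contains a spare vertex, which meets no rigid edge. Consider the event that steps $a,\dots,b-1$ land on spare vertices and that step $b$ lands on $z$. Each of these steps has conditional probability at least $1/q$. After them, the lift follows rigid edges to the marked edge. This proves the claim.

The *bad event* that the lift crosses no marked edge therefore has probability at most
$$(1-q^{-\kappa})^{\lfloor n/\kappa\rfloor}.$$
A path in $\Gamma''$ is determined by one of its oriented edges, the position of that edge, and the image of the path in $X$. So each bad event shares a random bijection with at most $2qn^2p(n)$ others.

The constants $q$ and $\kappa$ do not depend on $n$. By Lemma 5.1(1), the product of the last two bounds is less than $1/4$ for large $n$. By the Lovász local lemma [AS], with positive probability no bad event occurs. ∎

## 6. Quasiconvexity of the stairstep: Proof of Theorem 4.3

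### 6.1. From local to global

Write $(y\cdot z)_o$ for the Gromov product in $\Xi$, and let $\delta$ be a hyperbolicity constant. Fix a site $o=(T,x)$, with its element $\tau$. Let $T(x,D)$ be the set of $y\in T$ such that the part of $[x,y]$ within distance $D$ of $x$ lies in $\mathcal U_x$. By Proposition 4.1(1), this set contains every landing that has a neck at $o$.

**Lemma 6.1.** *There are constants $C$ and $D_0$ such that, for all $y,y'\in T(x,D_0)$ and all $k\ne0$,*
$$d(y,\tau^ky')\ge d(y,o)+d(o,\tau^ko)+d(\tau^ko,\tau^ky')-C .$$

*Proof.* Let $\Lambda\subset\partial\Xi$ be the limit set of $\mathcal U_x\subset T$. It is the union of the limit sets of the ordinary sheets $S_i$. For $k\ge1$, each $\tau^kS_j$ is a proper descendant of the special sheet $\tau T$. So Lemma 3.5 gives $\Lambda\cap\tau^k\Lambda=\emptyset$ for all $k\ne0$. In particular, $\Lambda$ contains neither of the fixed points $\tau^{\pm\infty}$.

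The three distances on the right of the inequality exceed the left side by
$$2(\tau^{-k}o\cdot y')_o+2(y\cdot\tau^ky')_o .$$
Suppose that this tends to infinity along sequences $y_n,y_n'\in T(x,n)$ and $k_n\ne0$.

After passing to a subsequence, $y_n$ and $y_n'$ converge in $T\cup\partial T$ to points in the closure of $\mathcal U_x$. The graph $\Xi$ is a hyperbolic tree of hyperbolic spaces with quasi-isometrically embedded edge spaces. By [Mi], the inclusion $T\to\Xi$ therefore extends continuously to the boundaries. So the two sequences converge to points of $\Xi\cup\Lambda$.

Since $\tau^{\pm\infty}\notin\Lambda$, the first Gromov product is bounded. If $k_n$ is constant along a subsequence, then the second product is bounded there, because $\Lambda\cap\tau^{k_n}\Lambda=\emptyset$. If $k_n\to\pm\infty$, then the bound on the first product gives $\tau^{k_n}y_n'\to\tau^{\pm\infty}$, and again the second product is bounded. This is a contradiction. ∎

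There are finitely many orbits of sites, so we may choose $C$ and $D_0$ uniformly. They do not depend on $D$.

*Proof of Theorem 4.3(1).* Let $D\ge D_0$. Distinct necks of a landing are more than $D$ apart in their sheet. Sheets are uniformly properly embedded in $\Xi$. So these necks are at $d$-distance at least $D'$, where $D'\to\infty$ as $D\to\infty$.

Every landing has at least two necks. Otherwise it would contain half of an ordinary sheet, and hence arbitrarily long leaf segments.

Consider a geodesic between two necks of $\widetilde W$. After extending it by a bounded amount, we may assume that it ends by crossing a landing. It then passes through necks $a_0,b_0,a_1,b_1,\dots,a_n$ with these properties:

- $a_i$ and $b_i$ lie on one riser, and are distinct for $i\ge1$;
- $b_i$ and $a_{i+1}$ are distinct necks of one landing.

Identify necks with their locations in $\Xi$. Lemma 6.1 gives
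$$(a_i\cdot a_{i+1})_{b_i}\le C/2,\qquad(b_{i-1}\cdot a_{i+1})_{a_i}\le C/2 .$$
The first inequality implies that $(a_{i-1}\cdot b_{i-1})_{a_i}\ge D'-C/2$. For large $D'$, hyperbolicity and the second inequality then give
$$(a_{i-1}\cdot a_{i+1})_{a_i}\le C/2+\delta .$$
We also have $d(a_i,a_{i+1})\ge D'-C$. The usual estimate for broken geodesics now yields, for large $D'$,
$$d(a_0,a_n)\ \ge\ \sum_i\bigl(d(a_i,a_{i+1})-C-4\delta\bigr)\ \ge\ \frac12\sum_i\bigl(d(a_i,b_i)+d(b_i,a_{i+1})\bigr).$$

Risers are quasi-isometrically embedded, since $\tau^k$ changes levels by $3|k|$. Landings are quasi-isometrically embedded, by Proposition 4.1(3) and Lemma 3.4. So the last sum is at least a fixed positive multiple of the length of the geodesic in $\widetilde W$.

The orbit map $\pi_1W\to\Xi$ is therefore a quasi-isometric embedding. Since $\pi_1W$ is torsion-free, (1) follows. ∎

### 6.2. The cocycle condition

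*Proof of Theorem 4.3(2).* The graph $V$ is compact, and finitely many 3-sheets pass through each vertex. So $L$ has finitely many orbits of necks, and finitely many orbits of pairs consisting of a tread and one of its vertices. By (1), the counts defining $\omega_W$ are finite. The cochain is $L$-invariant and has $L$-finite support.

Let $S\cap\widetilde V$ be a tread. By Proposition 4.1(1), its frontier in $S$ is exactly the set of necks of $\widetilde V$ that lie on $S$. By Proposition 4.1(2), $S$ is ordinary at all of these necks.

Consider the $2$-cell above an edge $\varepsilon=[v,w]$ of a sheet $S$. Let $S'$ be the third ancestor of $S$. The necks located in $S'$ along $\varepsilon$ are of two kinds.

- Those at which $S$ is special correspond bijectively, along the risers, to the necks located on $\varepsilon$ in $S$.
- Those at which $S$ is ordinary are the frontier points in $\varepsilon$ of the treads in $S$. A tread has an odd number of frontier points in $\varepsilon$ exactly when it contains one of $v,w$ but not the other.

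The first kind cancels the bottom edge of the cell modulo two, and the second kind cancels the two vertical edges. So $\omega_W$ is a cocycle. ∎

### 6.3. Essentiality

*Proof of Theorem 4.3(3).* Put $R_2=R_1+2+2\lambda$, and assume that $D>2R_2$. Let $1\ne g\in\ker h$ have axis $\ell\subset\mathcal T$.

**Positioning the axis.** Choose a sheet stabilized by $g$. Among the descendants of its parent that contain $\ell$, let $S^*$ have least level. This is possible by Lemma 3.2. Replace $g$ by a power that stabilizes $S^*$, and conjugate so that the parent of $S^*$ is $T$. Then $g\in F$, and no descendant of $T$ of depth two contains $\ell$.

We claim that some subpath of $\ell$ of $T$-length $R_1+2$ lies in no 3-sheet. Suppose not, and choose a 3-sheet for each such subpath. Consecutive choices overlap in length greater than $\lambda^2R$. By Lemma 3.3(1) they have the same parent. This common parent has depth two and contains all of $\ell$, a contradiction.

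Since $\ell$ lies in a child of $T$, every subpath of length $2\lambda$ crosses a lift of an edge of $E$. So there are a site $(T,x)$ on $\ell$, and a ray $\ell^+\subset\ell$ starting at $x$, whose initial segment of length $R_2$ lies in no 3-sheet.

Both sides of each marked point of $Z$ are necks. So some translate of some stairstep has a neck $\nu_0$ located at $(T,x)$ whose landing $\widetilde V$ lies on the side of $\ell^+$. We shall show that $\nu_0$ is the only neck of this stairstep located on the line $\ell$ in the sheet $T$. This line then crosses the support of the cocycle exactly once, so $g$ is cut.

**Overlaps with the axis.** We claim that, for every $k\in\mathbb Z$, the arc $\ell^+\cap\tau^k\mathcal U_x$ has length at most $R_2$ in $\tau^kT$.

For $k\ge0$, the set $\tau^k\mathcal U_x$ lies in the union of the 3-sheets of $T$ through $x$. So the claim follows from the choice of $\ell^+$ and from (2.1).

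For $k<0$, let $S_i$ be an ordinary sheet at $(T,x)$. The sheet $\tau^kS_i$ has level at least zero. It is not an ancestor of $S^*$, because the ancestor at that level is $\tau^{k+1}T$. Since $S^*$ has level $-1$, Lemma 3.3(1) bounds the diameter of $S^*\cap\tau^kS_i$ by $R_1$ in $\tau^kT$.

As $D>R_2$, Proposition 4.1(1) now gives
$$|\ell^+\cap\tau^k\widetilde V|_{\tau^kT}\le R_2\quad\text{for all }k\in\mathbb Z.\tag{6.1}$$

**Overlaps between landings.** Let $k\ge1$. By Lemma 3.3(1), $\mathcal U_x\cap\tau^k\mathcal U_x$ lies within $T$-distance $R_1$ of $x$. By Proposition 4.1(1) and (2.1), the same holds for $\widetilde V\cap\tau^k\widetilde V$. This argument applies at every riser. So two landings on one riser overlap in $\mathcal T$ only within distance $R_1$ of the common point of their necks, measured in either of their sheets.

**Conclusion.** The other necks on the riser of $\nu_0$ are located in sheets other than $T$. Let $\nu$ be a neck on a different riser. The geodesic from $\nu_0$ to $\nu$ in $\widetilde W$ crosses landings along arcs
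$$[x_0,x_1],\ [x_1,x_2],\ \dots,\ [x_{n-1},x_n]\ \subset\mathcal T,$$
where $x_0=x$ and $\nu$ is located at the point $x_n$.

Each arc has length greater than $D$ in its own sheet. It overlaps each neighboring arc in length at most $R_1$. So $[x_0,x_n]$ is obtained by cancelling these overlaps, and it contains an initial part of $[x_0,x_1]$ of length greater than $D-R_1>R_2$.

This initial part starts in the direction of $\ell^+$, and by (6.1) it leaves $\ell$. Hence $x_n\notin\ell$. ∎

## 7. Generalization: arbitrary endomorphisms

Let $G=F*_\theta$ be hyperbolic. If $\theta$ is surjective, then Theorem 1.2 is [HW15]. So assume that it is not. Then $F$ has rank at least two.

Mutanguha's structure theorem [Mu] provides an expanding immersion $f:T\to T$ for $\theta$, not necessarily free. It also provides a possibly trivial free factor system $\mathcal A$ with these properties:

- the factors of $\mathcal A$ are elliptic in $T$;
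- $\theta$ permutes them up to conjugacy, mapping each one onto a conjugate of a factor;
- some power of $\theta$ carries every vertex stabilizer into a conjugate of a factor of $\mathcal A$.

We need the following consequence:
$$\theta(F_v)=F_{f(v)}\quad\text{whenever the }F\text{-orbit of the vertex }v\text{ is periodic under }f.\tag{7.1}$$
To see this, suppose that $F_v\ne1$. A suitable power of $\theta$, followed by an inner automorphism, gives a map $\psi$ with $\psi(F_v)\le A\le F_v$, where $A$ is conjugate to a factor of $\mathcal A$. We may arrange that $\psi(A)$ is conjugate to $A$, and hence equal to $A$. Injectivity then gives $F_v=A=\psi(F_v)$. So each map around the periodic cycle is onto.

As before, we pass to a power so that (2.1) holds.

### 7.1. The peripheral subgroups

For $z\in\mathcal T$, let $P_z$ be its stabilizer in $G$, and put $A_z=P_z\cap\ker h$. Call $z$ *singular* if $A_z\ne1$.

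A singular point $z$ is a vertex of $T_n$ for all large $n$. The $F$-orbits of the vertices $t^nz$ of $T$ are eventually periodic. So there are finitely many $G$-orbits of singular points, and $h(P_z)\ne0$. By (7.1), $A_z$ is the stabilizer of $z$ in $G_{T_n}$ for all large $n$. Hence $A_z$ is finitely generated and free, and $P_z=A_z\rtimes\mathbb Z$.

Let $\mathcal P$ consist of one group $P_z$ for each orbit of singular points. If there are no singular points, then Theorem 1.5 applies, so we assume that $\mathcal P$ is nonempty.

**Lemma 7.1.** *The collection $\mathcal P$ is malnormal. Its members are quasiconvex and virtually special.*

*Proof.* For malnormality, it suffices to show that no $g\ne1$ fixes two points $z\ne z'$ of $\mathcal T$. This is clear if $h(g)=0$. Otherwise we may assume that $h(g)=-k<0$. Then $gT_n=T_{n-k}$ for large $n$. So the arc $[z,z']$ has the same length in $T_n$ and in $T_{n-k}$, contradicting (2.1).

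For quasiconvexity, fix a singular point $z$, and write $P=P_z$ and $A=A_z$. A generator of the $\mathbb Z$ factor of $P$ translates along a line of sheets $(S_n)_{n\in\mathbb Z}$, where $S_n$ has level $n$ and $S_n=T_n$ for large $n$. The point $z$ is a vertex of every $S_n$, with stabilizer $A$. The line is $P$-invariant.

The directions of $S_n$ at $z$ form a free $A$-set with finitely many orbits. These sets increase with $n$, while the number of orbits is periodic in $n$. So they all equal the set $\mathcal D$ of directions of $\mathcal T$ at $z$. The group $P$ acts on $\mathbb Z\times\mathcal D$ by $g(n,\eta)=(n+h(g),g\eta)$. This action is free and has finitely many orbits.

Choose $y\in T$ outside the countable set $Gz$. Define a $P$-equivariant map
$$\Phi:G\to\mathbb Z\times\mathcal D,\qquad\Phi(g)=(n(g),\eta(g)).$$
Here $S_{n(g)}$ is the first ancestor of $gT$ on the line, and $\eta(g)$ is the direction at $z$ that contains $gy$.

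Let $s$ be $t$ or an element of a fixed basis of $F$. We claim that the pairs $(\Phi(g),\Phi(gs))$ form finitely many $P$-orbits. We always have $|n(g)-n(gs)|\le1$, so the claim is clear for the pairs with $\eta(g)=\eta(gs)$. For the other pairs, $z$ lies on the arc $g[y,sy]\subset gT$. There are two cases.

- *The point $z$ is a vertex of $gT$.* Then $g^{-1}z$ is one of the finitely many vertices on $[y,sy]$. So $g$ lies in one of finitely many right cosets of $P$.
- *The point $z$ is not a vertex of $gT$.* Let $S$ be the highest ancestor of $gT$ in which $z$ is not a vertex, and let $\varepsilon$ be the edge of $S$ that contains $z$. Since $z$ is a vertex of $S^+$, there are finitely many $P$-orbits of such pairs $(S,\varepsilon)$. The sheet $S$ is not on the line, so it determines $n(g)$. The edge $\varepsilon$ determines $\{\eta(g),\eta(gs)\}$.

This proves the claim. Composing $\Phi$ with an equivariant map $\mathbb Z\times\mathcal D\to P$ gives a $P$-equivariant Lipschitz map $G\to P$. So $P$ is undistorted, and hence quasiconvex and hyperbolic. It is virtually special by [HW15] and [Ag13]. ∎

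### 7.2. Proof of Theorem 1.2

Fix a large integer $k$. For $z\in\mathcal T$, let $A_z'$ be the intersection of all subgroups of index at most $k$ in $A_z$. Let $\bar G$ be the quotient of $G$ by the normal subgroup generated by all the $A_z'$.

This is the Dehn filling of $(G,\mathcal P)$ with kernels $A_z'\lhd P_z$. For large $k$ these kernels avoid any given finite subset of $G\setminus\{1\}$. By the Dehn filling theorem, recalled in Section A.1, $\bar G$ is then hyperbolic relative to the virtually cyclic groups $P_z/A_z'$. So $\bar G$ is hyperbolic.

**Lemma 7.2.** *For large $k$, the group $\bar G$ is virtually special.*

*Proof.* In the graph of groups $T/F$, replace each vertex group $F_v$ by its finite quotient $F_v/(F_v\cap A_v')$. This gives a virtually free quotient $\bar F$ of $F$. It acts with trivial edge stabilizers on a locally finite tree $\bar T$, which is a quotient of $T$. For large $k$ the nontrivial vertex groups stay nontrivial, so $\bar T$ has no leaves.

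Since $tA_v't^{-1}=A'_{f(v)}$, the maps $\theta$ and $f$ induce maps $\bar\theta$ and $\bar f$. Each singular point has a translate $v\in T$ with $A_v\le F$. Therefore
$$\bar G=\langle\bar F,t\mid tut^{-1}=\bar\theta(u)\rangle .$$

We check that $\bar f$ is locally injective. The group $A_v$ acts freely on the directions of $\mathcal T$ at a vertex $v$ of $T$. It suffices to show that if two directions of $T$ at $v$ differ by $a\in A_v'$, then $a\in F_v$.

Let $\eta_1,\dots,\eta_s$ represent the $F_v$-orbits of directions of $T$ at $v$. Suppose that $ab\eta_i=b'\eta_j$, with $b,b'\in F_v$. If $i=j$, then $a=b'b^{-1}\in F_v$. If $i\ne j$, then $\eta_j=c_{ij}\eta_i$ for a unique $c_{ij}\in A_v\setminus F_v$, and
$$c_{ij}=b'^{-1}ab\in F_vA_v' .$$
By M. Hall's theorem, the finitely generated subgroup $F_v$ is separable in $A_v$. So this is impossible for large $k$. Up to the action of $F$ there are only finitely many such conditions.

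Thus $\bar f$ is injective. So is $\bar\theta$, since edge stabilizers are trivial.

Choose a finite quotient $Q$ of $\bar F$ with torsion-free kernel. Let $F_0$ be the intersection of the kernels of all homomorphisms $\bar F\to Q$. It is a $\bar\theta$-invariant free subgroup of finite index, and $\bar f$ is a free expanding immersion for $\bar\theta|_{F_0}$.

The index of $\bigcup_nt^{-n}F_0t^n$ in $\bigcup_nt^{-n}\bar Ft^n$ is at most $[\bar F:F_0]$. So $F_0*_{\bar\theta}$ has finite index in $\bar G$, and Theorem 1.5 applies to it. ∎

Let $B$ be the finite set given by Theorem 1.6 for $(G,\mathcal P)$. Take $k$ so large that, in addition, the groups $A_z'$ avoid $B$.

The images of the members of $\mathcal P$ form an almost malnormal quasiconvex collection in the virtually special hyperbolic group $\bar G$. The malnormal special quotient theorem ([Wi]; see [AGM16, Corollary 2.8]) says that filling such a collection along sufficiently deep finite index normal subgroups gives a virtually special group. Since the groups $P_z/A_z'$ are residually finite, we may choose these subgroups to avoid the images of the sets $B\cap P_z$.

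The result is a virtually special filling of $G$ whose kernels have finite index in the $P_z$ and avoid $B$. By Lemma 7.1 and Theorem 1.6, $G$ is virtually special. ∎

### 7.3. Linearity, virtual fibering and infinite rank

*Proof of Corollary 1.3.* Virtually special groups are linear over $\mathbb Z$ [HaW] and virtually RFRS [Ag08]. The group $G$ has cohomological dimension at most two. Its $\ell^2$-Betti numbers vanish, since it is a mapping torus [Lü].

Under these hypotheses, [Ki, Theorem 5.4] gives a finite index subgroup that maps onto $\mathbb Z$ with kernel $N$ of type $FP_2$ over $\mathbb Q$. Fel'dman's theorem on dimensions of extensions [Bi] gives $\operatorname{cd}_{\mathbb Q}N\le1$. Since $N$ is finitely generated and torsion-free, it is free of finite rank [Du]. ∎

*Proof of Corollary 1.4.* The group $G$ is finitely generated. By Feighn–Handel [FH], it is an HNN extension of a finitely generated free group in which one of the two associated subgroups is a free factor.

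Chong and Wise [CW] embed every such group in an ascending HNN extension $G'$ of a finitely generated free group, in such a way that $G'$ is hyperbolic relative to $G$. As $G$ is hyperbolic, $G'$ is hyperbolic and $G$ is quasiconvex in it. Now apply Theorem 1.2 to $G'$. ∎

## Appendix A. Walls and Dehn fillings

We prove Theorem 1.6. Agol, Groves and Manning [AGM09] push quasiconvex subgroups forward to long fillings. We use the same geometry to pull them back.

### A.1. Background

The group $G$ is hyperbolic relative to $\mathcal P$ [Bo]. Let $\mathcal X$ be the cusped space of [GM08]. It is a Cayley graph of $G$ with a combinatorial horoball attached to each coset $gP$. The *depth* of a point is its distance from the Cayley graph.

Given subgroups $N_P\lhd P$, let $K$ be their normal closure, and let $\pi:G\to\bar G=G/K$ be the quotient map. A statement holds for *sufficiently long* fillings if it holds whenever the $N_P$ avoid some fixed finite subset of $G\setminus\{1\}$.

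There is $\delta$ such that, for every $r$, all sufficiently long fillings have the following properties.

- (F1) Each $P/N_P$ embeds in $\bar G$, and $\bar G$ is hyperbolic relative to these subgroups [Os, GM08].
- (F2) Both $\mathcal X$ and $\bar{\mathcal X}=\mathcal X/K$ are $\delta$-hyperbolic [AGM09, Proposition 2.3]. Up to loops and multiple edges, $\bar{\mathcal X}$ is the cusped space of $\bar G$. Its horoballs are quasiconvex, with a constant depending only on $\delta$ [GM08].
- (F3) The covering $\mathcal X\to\bar{\mathcal X}$ is an isometry on each ball of radius $5r$ centered at depth at most $2r$. This follows from the injectivity of long fillings on any given finite set [Os].
- (F4) $K$ is a free product of conjugates of the $N_P$ [DGO].

We choose $r$ below, in terms of $\delta$ alone. This determines the set $B$ of Theorem 1.6. From now on each $P/N_P$ is finite, so $\bar G$ is hyperbolic.

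### A.2. Lifting quasiconvex subgroups

**Lemma A.1.** *Let $\bar L\le\bar G$ be quasiconvex. Every finitely generated subgroup $L_0\le\pi^{-1}(\bar L)$ is contained in a quasiconvex subgroup $L$ of $G$ with $L\le\pi^{-1}(\bar L)$.*

*Proof.* Let $C$ be a finite connected subgraph of the Cayley graph that contains $1$ and a generating set of $L_0$. Let $\bar Y_0\subset\bar{\mathcal X}$ be the union of all geodesics with endpoints in $\bar L\pi(C)$. Let $\bar Y_1$ be the union of $\bar Y_0$ and all the horoballs that meet it.

The set $\bar Y_1$ is $c$-quasiconvex, for an integer $c$ depending only on $\delta$. Let $\bar Y$ be its closed $c$-neighborhood. Any two points of $\bar Y$ at distance $s$ are joined inside $\bar Y$ by a path of length at most $s+4c$.

The peripheral subgroups of $\bar G$ are finite, so its Cayley graph is quasi-isometrically embedded in $\bar{\mathcal X}$. Hence $\bar Y_0$ lies in a bounded neighborhood of $\bar L$, and so do the bases of the added horoballs. Thus $\bar Y\cap\bar G$ consists of finitely many $\bar L$-orbits.

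Let $Y$ be the component of the preimage of $\bar Y$ that contains $C$. Let $L$ be its stabilizer in $\pi^{-1}(\bar L)$. Then $L_0\le L$, and $Y\cap G$ consists of finitely many $L$-orbits.

By the local-to-global principle, we can choose $r>4c$, depending only on $\delta$, with the following property. A path in $\mathcal X$ is a uniform quasigeodesic provided that each subpath of length at most $r$ is at most $4c$ longer than the distance between its endpoints.

We verify this condition for geodesics in the path metric of $Y$. Let $\beta$ be such a geodesic, of length at most $r$, from $y$ to $y'$.

- *The point $y$ has depth at most $2r$.* Join the images of $y$ and $y'$ in $\bar Y$ by a path of length at most $d(y,y')+4c$. By (F3) it lifts to a path from $y$ to $y'$, and the lift lies in $Y$. So $|\beta|\le d(y,y')+4c$.
- *The point $y$ has depth greater than $2r$.* Then the image of its horoball belongs to $\bar Y_1$. So $Y$ contains the whole horoball, including the $r$-ball about $y$. Hence $\beta$ is a geodesic of $\mathcal X$.

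It follows that $Y$ is quasiconvex in $\mathcal X$. By construction, points of $Y$ of bounded depth lie at bounded distance from $Y\cap G$, and so from $L$. The same therefore holds for points of bounded depth on geodesics between elements of $L$. This is one of the equivalent definitions of relative quasiconvexity of $L$ [Hr].

Suppose that $L\cap gPg^{-1}$ is infinite. Then geodesics between points of $L$ go arbitrarily deep into the horoball over $gP$. So $Y$ contains this horoball, and $gN_Pg^{-1}\le L$.

Thus $L$ meets each peripheral conjugate in a subgroup that is finite or of finite index. A relatively quasiconvex subgroup with this property is finitely generated and undistorted [Hr, Sections 9 and 10]. So $L$ is quasiconvex in $G$. ∎

### A.3. Proof of Theorem 1.6

The group $\bar G$ acts properly and cocompactly on a CAT(0) cube complex. Its hyperplanes give finitely many orbits of quasiconvex walls. Every element of infinite order is cut by one of them.

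Fix one such wall, with group $\bar L$, and put $\hat L=\pi^{-1}(\bar L)$. Pull the partition back to $G$. Let $\omega$ be its coboundary on the Cayley complex of a finite presentation of $G$. This cocycle is $\hat L$-invariant and has $\hat L$-finite support.

Call two edges of the support adjacent if they lie on a common $2$-cell. Each connected component $c$ of this relation is itself the support of a cocycle. There are finitely many $\hat L$-orbits of components. The stabilizer $L_0$ of $c$ in $\hat L$ acts freely and cocompactly on the connected, locally finite adjacency graph of $c$. So $L_0$ is finitely generated.

For one component $c$ in each orbit, choose $L$ by Lemma A.1. Let $\omega_c$ be the cocycle supported on the union of the $L$-translates of $c$. It defines a quasiconvex wall of $G$. Since $L_0\le L\le\hat L$, the support of $\omega$ is the disjoint union of the supports of the distinct $\hat L$-translates of the cocycles $\omega_c$.

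Suppose that the original wall cuts $\pi(g)$. Then a $g$-periodic path crosses $\omega$ a finite odd number of times. So it crosses some translate of some $\omega_c$ a finite odd number of times.

Carry this out for each orbit of walls of $\bar G$. We obtain finitely many quasiconvex walls in $G$ whose translates cut every element with infinite order image in $\bar G$.

Let $Q\le G$ be a quasiconvex subgroup containing no such element. Then $\pi(Q)$ is a torsion subgroup of a hyperbolic group, so it is finite. Hence $Q\cap K$ has finite index in $Q$.

By (F4) and the Kurosh subgroup theorem, $Q\cap K$ is a free product of a finitely generated free group and finitely many subgroups of conjugates of the $N_P$. Each of these subgroups is a retract of $Q\cap K$, so it is undistorted in $G$. It is therefore quasiconvex in the corresponding conjugate of $P$, and hence virtually special.

So $Q$ is virtually special, and Proposition 2.2 completes the proof. ∎

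## References

[Ag08] I. Agol, *Criteria for virtual fibering*, J. Topol. 1 (2008).

[Ag13] I. Agol, *The virtual Haken conjecture*, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013).

[AGM09] I. Agol, D. Groves and J. Manning, *Residual finiteness, QCERF and fillings of hyperbolic groups*, Geom. Topol. 13 (2009).

[AGM16] I. Agol, D. Groves and J. Manning, *An alternate proof of Wise's malnormal special quotient theorem*, Forum Math. Pi 4 (2016).

[AS] N. Alon and J. Spencer, *The Probabilistic Method*, Wiley.

[Bi] R. Bieri, *Homological Dimension of Discrete Groups*, Queen Mary College Mathematics Notes.

[Bo] B. Bowditch, *Relatively hyperbolic groups*, Internat. J. Algebra Comput. 22 (2012).

[BS] A. Borisov and M. Sapir, *Polynomial maps over finite fields and residual finiteness of mapping tori of group endomorphisms*, Invent. Math. 160 (2005).

[Bu] J. Button, *Strictly ascending HNN extensions of finite rank free groups that are linear over Z*, arXiv:1302.5370.

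[CLR] D. Cooper, D. Long and A. Reid, *Bundles and finite foliations*, Invent. Math. 118 (1994).

[CW] H. K. Chong and D. Wise, *Embedding partial HNN extensions in ascending HNN extensions*, arXiv preprint (2024).

[DGO] F. Dahmani, V. Guirardel and D. Osin, *Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces*, Mem. Amer. Math. Soc. 245 (2017).

[DKM] F. Dahmani, S. Krishna M S and J. P. Mutanguha, *Hyperbolic hyperbolic-by-cyclic groups are cubulable*, arXiv:2306.15054.

[DS] C. Druţu and M. Sapir, *Non-linear residually finite groups*, J. Algebra 284 (2005).

[Du] M. Dunwoody, *Accessibility and groups of cohomological dimension one*, Proc. London Math. Soc. 38 (1979).

[FH] M. Feighn and M. Handel, *Mapping tori of free group automorphisms are coherent*, Ann. of Math. 149 (1999).

[Gi] R. Gitik, *Ping-pong on negatively curved groups*, J. Algebra 217 (1999).

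[GM08] D. Groves and J. Manning, *Dehn filling in relatively hyperbolic groups*, Israel J. Math. 168 (2008).

[GM23] D. Groves and J. Manning, *Hyperbolic groups acting improperly*, Geom. Topol. 27 (2023).

[HaW] F. Haglund and D. Wise, *Special cube complexes*, Geom. Funct. Anal. 17 (2008).

[Hr] G. C. Hruska, *Relative hyperbolicity and relative quasiconvexity for countable groups*, Algebr. Geom. Topol. 10 (2010).

[HW15] M. Hagen and D. Wise, *Cubulating hyperbolic free-by-cyclic groups: the general case*, Geom. Funct. Anal. 25 (2015).

[HW16] M. Hagen and D. Wise, *Cubulating hyperbolic free-by-cyclic groups: the irreducible case*, Duke Math. J. 165 (2016).

[JZ] A. Jaikin-Zapirain, *Free groups are $L^2$-subgroup rigid*, arXiv:2403.09515.

[Ki] D. Kielak, *Residually finite rationally solvable groups and virtual fibring*, J. Amer. Math. Soc. 33 (2020).

[Li] M. Linton, *Embedding finitely generated free-by-cyclic groups in {finitely generated free}-by-cyclic groups*, arXiv:2510.10178.

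[Lü] W. Lück, *$L^2$-Betti numbers of mapping tori and groups*, Topology 33 (1994).

[Mi] M. Mitra, *Cannon–Thurston maps for trees of hyperbolic metric spaces*, J. Differential Geom. 48 (1998).

[Mj] M. Mj, *Cubulating surface-by-free groups*, with an appendix by J. Manning, M. Mj and M. Sageev, arXiv:1908.03545.

[Mu] J. P. Mutanguha, *The dynamics and geometry of free group endomorphisms*, Adv. Math. 384 (2021).

[OA] OpenAI, *Virtual compact specialness of hyperbolic one-relator groups*, preprint (2026), github.com/openai/math.

[Os] D. Osin, *Peripheral fillings of relatively hyperbolic groups*, Invent. Math. 167 (2007).

[RZ] L. Ribes and P. Zalesskii, *On the profinite topology on a free group*, Bull. London Math. Soc. 25 (1993).

[Sag] M. Sageev, *Codimension-1 subgroups and splittings of groups*, J. Algebra 189 (1997).

[Sap] M. Sapir, *Some group theory problems*, arXiv:0704.2899.

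[Wi] D. Wise, *The Structure of Groups with a Quasiconvex Hierarchy*, Ann. of Math. Stud. 209 (2021).

[WZ] J. Wilson and P. Zalesskii, *Conjugacy separability of certain Bianchi groups and HNN extensions*, Math. Proc. Cambridge Philos. Soc. 123 (1998).
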